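\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf 1}

\begin{document}

\title{The roots of unity form a Sidon set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the set of all roots of unity is a Sidon set in the additive group of complex numbers. This settles the case left open by Ramsey and Graham, who proved the Sidon property when the primes dividing the orders have a convergent sum of reciprocals. The proof passes to integer relations by Kronecker's theorem, and then shows that few of these relations have small coefficients. We give two applications. A quantum walk on any path or cycle transfers a state between any two vertices with amplitude at least an absolute constant. The maximum number of unit distances with rational angle among $N$ points in the plane has order $N\log N$.
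\end{abstract}

\section{Introduction}

Kronecker's approximation theorem connects the size of an exponential sum with the integer relations among its frequencies. If there are no relations, then all the terms can be brought nearly into phase at once. A set $E\subset\R^d$ is a \emph{Sidon set} (in the discrete group $\R^d$) if this remains true up to a constant factor, that is, if there is a $\kappa>0$ such that
\begin{equation}\label{eq:sidon}
\sup_{t\in\R^d}\Big|\sum_{y\in E}a_y e^{i\langle t,y\rangle}\Big|\ \geq\ \kappa\sum_{y\in E}|a_y|
\end{equation}
for every finitely supported $a:E\to\C$. A set is \emph{quasi-independent} if it satisfies no nontrivial relation with coefficients $0,\pm1$. Pisier \cite{Pisier} showed that a set not containing $0$ is Sidon exactly when each of its finite subsets has a quasi-independent subset of proportional size (see also \cite{Bourgain,GrahamHare}).

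Ramsey and Graham \cite{RamseyGraham} studied these properties for roots of unity, regarded as points of $\C=\R^2$. For a set $\mathcal P$ of primes, they proved that the roots of unity whose orders have all their prime factors in $\mathcal P$ form a finite union of linearly independent sets if and only if $\sum_{p\in\mathcal P}1/p<\infty$. In that case they form a Sidon set. This leaves open whether the set of all roots of unity is Sidon, and we know of no later work deciding the question. The difficulty is that the group $\mu_n$ of $n$th roots of unity spans a space of dimension only $\varphi(n)$ over $\Q$, and $\varphi(n)/n$ can be as small as a constant times $1/\log\log n$.

The same relations govern the quantum walk $U(t)=e^{itA}$ on a path or a cycle with adjacency matrix $A$, because every eigenvalue is the sum of two conjugate roots of unity. Kronecker's theorem was used in \cite{GKSS,PalBhattacharjya,vanBommel} to decide when these graphs have pretty good state transfer, and recently in \cite{Kang} to study mixing. Our starting point is the work of Chan, Drazen, Eisenberg, Kempton and Lippner \cite{CDEKL} on pretty good fractional revival. They turn a question about attainable phases into one about all integer relations among the eigenvalues. They then control the relations by viewing them as vanishing sums of roots of unity and splitting these along residue classes modulo a prime. We follow the same two steps. Where they extract a divisibility property of the coefficients, we extract a bound on the number of relations of a given size.

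Our main result is the following.

\begin{theorem}\label{thm:main}
The set of all roots of unity is a Sidon set. There is an absolute constant $c>0$ such that every finite set $S$ of roots of unity has a quasi-independent subset with at least $c|S|$ elements.
\end{theorem}

We give two applications.

\begin{theorem}\label{thm:walk}
There is an absolute constant $\kappa>0$ with the following property. Let $A=\sum_r\theta_rE_r$ be the spectral decomposition of the adjacency matrix of a path or a cycle. Then for all vectors $x,x'$,
\[
\kappa\sum_r|x^*E_rx'|\ \leq\ \sup_{t\in\R}|x^*U(t)x'|\ \leq\ \sum_r|x^*E_rx'|.
\]
In particular, $\sup_{t>0}|U(t)(u,v)|\geq\kappa/2$ for any two vertices $u$ and $v$.
\end{theorem}

\begin{theorem}\label{thm:unit}
Among $N\geq2$ points in the plane, the maximum number of pairs that are at unit distance, and whose angle with the horizontal axis is a rational multiple of $\pi$, is $\Theta(N\log N)$.
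\end{theorem}

Pretty good state transfer and fractional revival in paths and cycles occur only for special lengths and special pairs of vertices \cite{CDEKL,PalBhattacharjya,vanBommel}. By contrast, Theorem \ref{thm:walk} has no exceptions. Theorem \ref{thm:unit} concerns the rational-angle case of Erd\H{o}s's unit distance problem. Schwartz, Solymosi and de Zeeuw \cite{SSZ} proved the upper bound $N^{1+6/\sqrt{\log N}}$ for this case, and a lower bound of order $N\log N$ comes from the familiar projection of a cube.

Our principal tool, and the main new step, is an estimate for a Gaussian sum over the lattice of vanishing sums of roots of unity (Lemma \ref{lem:count} below). In a dimension count each prime $p$ costs a proportion $1/p$, and these losses have a divergent sum. In our estimate it costs $O\big(1/(p(\log p)^{2/5})\big)$, and the sum converges. We do not decide the stronger question of whether the roots of unity are a finite union of quasi-independent sets.

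\section{Sidon sets}\label{sec:sidon}

For a finite subset $S$ of an abelian group and $r\in\Z^S$, write $\sigma(r)=\sum_{y\in S}r_y\,y$. We call $r$ a \emph{relation} if $\sigma(r)=0$.

\begin{definition}
Let $K$ be a positive integer. A finite set $B$ is \emph{$K$-independent} if the only relation $r\in\Z^B$ with $\|r\|_\infty\leq K$ is $r=0$.
\end{definition}

Thus $1$-independent means quasi-independent. Observe that $K$-independence is preserved when we pass to a subset or change the signs of some elements. For subsets of $\C$ it is also preserved by rotations. If $B$ is $2$-independent, then the sums $\sigma(r)$ with $r\in\{0,\pm1\}^B$ are all distinct. We write $\pm B$ for $B\cup(-B)$.

\subsection{A sufficient condition}

We use Kronecker's theorem in the following form.

\begin{lemma}[Kronecker]\label{lem:kron}
Let $\Gamma$ be a finitely generated subgroup of $\R^d$. Every homomorphism $\chi$ from $\Gamma$ to the unit circle is a pointwise limit of homomorphisms $y\mapsto e^{i\langle t,y\rangle}$ with $t\in\R^d$.
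\end{lemma}

For $d=1$ this is the statement used in \cite{CDEKL}, since phases assigned to the generators define a homomorphism exactly when they respect all relations. The general case follows by choosing $v\in\R^d$ such that $y\mapsto\langle v,y\rangle$ is injective on the countable group $\Gamma$.

The next theorem is an easy case of the criteria of Pisier and Bourgain \cite{Pisier,Bourgain}. We include the proof, which is the classical argument with Riesz products.

\begin{theorem}\label{thm:riesz}
Let $E\subset\R^d$ be finite, with $E\cap(-E)=\emptyset$, and let $0<c\leq1$. Suppose that there is a random $2$-independent subset $B\subseteq E$ which contains each element of $E$ with probability at least $c$. Then $\pm E\cup\{0\}$ satisfies (\ref{eq:sidon}) with $\kappa=c^2/18$.
\end{theorem}

\begin{proof}
Let $G$ be the compact group of all characters of the group $\Gamma$ generated by $E$, with its Haar probability measure. Then $\int_G\chi(y)\,d\chi=0$ for every nonzero $y\in\Gamma$. Put $f(\chi)=\sum_ya_y\chi(y)$, the sum being over $\pm E\cup\{0\}$. By Lemma \ref{lem:kron}, the left side of (\ref{eq:sidon}) equals $\|f\|_\infty$.

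First suppose that $f$ is real, so that $a_{-y}=\overline{a_y}$. Write $a_y=|a_y|\epsilon_y$ with $|\epsilon_y|=1$, let $\lambda=c/2$, and define
\[
R_B(\chi)=\prod_{y\in B}\big(1+\lambda\epsilon_y\chi(y)+\lambda\overline{\epsilon_y\chi(y)}\big)\ \geq 0 .
\]
Expanding the product gives one multiple of $\chi(\sigma(r))$ for each $r\in\{0,\pm1\}^B$, with a coefficient of modulus $\lambda^{\|r\|_1}$. The sums $\sigma(r)$ are distinct. Hence $\int R_B=1$, and $\int\chi(y)R_B=\lambda\overline{\epsilon_y}$ for $y\in B$. If $y\in E\setminus B$, then $-y$ is not in $\pm B\cup\{0\}$, so $|\int\chi(y)R_B|\leq\lambda^2$. It follows that
\[
\max_G\,(f-a_0)\ \geq\ \int(f-a_0)R_B\ \geq\ 2\lambda\sum_{y\in B}|a_y|-2\lambda^2\sum_{y\in E}|a_y| .
\]
Taking the expectation over $B$, we obtain
\[
\max_G\,(f-a_0)\ \geq\ 2\lambda(c-\lambda)\sum_{y\in E}|a_y|=\frac{c^2}{4}\sum_{y\neq0}|a_y| .
\]
Since $|a_0|=|\int f|\leq\|f\|_\infty$, this gives $\sum_y|a_y|\leq(1+8/c^2)\|f\|_\infty\leq9\|f\|_\infty/c^2$. For complex $f$, apply this bound to its real and imaginary parts and add.
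\end{proof}

\section{Roots of unity}\label{sec:roots}

All three of our theorems will follow from the next one.

\begin{theorem}\label{thm:random}
For every positive integer $K$ there is a $c_K>0$ with the following property. For every $n$ there is a random $K$-independent subset $B\subseteq\mu_n$ such that
\[
\Pr\big(y\in\pm B\text{ and }y'\in\pm B\big)\geq c_K
\]
for all $y,y'\in\mu_n$, not necessarily distinct.
\end{theorem}

We first show that $\mu_m$ has few relations with small coefficients when $m$ is squarefree and has no small prime factor. We then find a large independent subset of such a $\mu_m$, and finally deal with small and repeated primes by linear algebra. Throughout, $p$ and $q$ denote primes, and $\zeta_n=e^{2\pi i/n}$.

\subsection{Counting relations}

For a lattice $\Lambda$ in a Euclidean space and $\alpha>0$, define
\[
\Theta(\Lambda,\alpha)=\sum_{v\in\Lambda}e^{-\alpha|v|^2}.
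\]
We need two standard facts about these sums.

\begin{lemma}\label{lem:gauss}
Let $\alpha>0$.
\begin{enumerate}
\item If $x$ is in the real span of $\Lambda$, then $\sum_{v\in\Lambda}e^{-\alpha|v+x|^2}\leq\Theta(\Lambda,\alpha)$.
\item $\log\Theta(\Z,\alpha)\leq2/\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Poisson summation, the sum in the first item is a Fourier series in $x$ with positive coefficients, so it is largest at $x=0$. For the second, use $e^{-s}\leq1/(es)$ to get
\[
\log\Theta(\Z,\alpha)\leq2\sum_{k\geq1}e^{-\alpha k^2}\leq\frac{\pi^2}{3e\alpha}<\frac2\alpha. \qedhere
\]
\end{proof}

The next two lemmas apply the first item to a sublattice and the corresponding quotient. This device is common in the geometry of numbers (see for instance \cite{RegevSD}).

Let $m$ be squarefree, and let $\Lambda_m\subset\Z^{\mu_m}$ be the lattice of relations among the $m$th roots of unity. Let $V_m$ be its orthogonal complement in $\R^{\mu_m}$, and let $\pi_m$ be the orthogonal projection onto $V_m$. Put
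\[
L_m=\pi_m(\Z^{\mu_m}).
\]
An integer vector with a nonzero multiple in $\Lambda_m$ is itself in $\Lambda_m$. Therefore, for $r,r'\in\Z^{\mu_m}$,
\begin{equation}\label{eq:kernel}
\sigma(r)=\sigma(r')\quad\text{if and only if}\quad\pi_m(r)=\pi_m(r').
\end{equation}

Since $\mu_m=\prod_{q\mid m}\mu_q$, we may identify $\R^{\mu_m}$ with $\bigotimes_{q\mid m}\R^{\mu_q}$. The indicator vector of each coset of each $\mu_q$ is a relation. So $V_m$ is contained in $\bigotimes_{q\mid m}V_q$, where $V_q=\1^\perp$. Both spaces have dimension $\varphi(m)$, and hence
\[
V_m=\bigotimes_{q\mid m}V_q,\qquad\pi_m=\bigotimes_{q\mid m}\pi_q .
\]
Finally, let $H_k=1+\frac12+\cdots+\frac1k$ and
\[
h(q)=\frac{q-1+H_{q-1}}{q}\ \geq1 .
\]

\begin{lemma}\label{lem:quotient}
For squarefree $m$ and $\beta>0$,
\[
\log\Theta(L_m,\beta)\leq\frac{2m}{\beta}\prod_{q\mid m}h(q).
\]
\end{lemma}

\begin{proof}
Let $e_0,\ldots,e_{q-1}$ be the standard basis of $\R^{\mu_q}$, and for $1\leq j\leq q-1$ put
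\[
g_j=e_j-\frac{e_0+e_1+\cdots+e_j}{j+1}.
\]
These vectors form an orthogonal basis of $V_q$, and
\[
\langle e_j,g_j\rangle=|g_j|^2=\frac{j}{j+1},\qquad\langle e_{j'},g_j\rangle=0\quad\text{for }j'>j.
\]
Since $\pi_q(\1)=0$, the vectors $\pi_qe_1,\ldots,\pi_qe_{q-1}$ form a $\Z$-basis of $L_q$.

For a tuple $J=(j_q)_{q\mid m}$ with $1\leq j_q\leq q-1$, let
\[
b_J=\bigotimes_{q\mid m}\pi_qe_{j_q},\qquad g_J=\bigotimes_{q\mid m}g_{j_q}.
\]
The $b_J$ form a $\Z$-basis of $L_m$, and the $g_J$ form an orthogonal basis of $V_m$. Order the tuples lexicographically. Then $\langle b_J,g_J\rangle=|g_J|^2$, and $\langle b_{J'},g_J\rangle=0$ whenever $J'>J$. Thus for $w=\sum_Jk_Jb_J$ we have
\[
|w|^2=\sum_J|g_J|^2(k_J+s_J)^2,
\]
where the real number $s_J$ depends only on the $k_{J'}$ with $J'<J$.

Now sum $e^{-\beta|w|^2}$ over the integers $k_J$, one at a time, beginning with the largest $J$. By the first item of Lemma \ref{lem:gauss}, each summation contributes a factor of at most $\Theta(\Z,\beta|g_J|^2)$. By the second item,
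\[
\log\Theta(L_m,\beta)\leq\frac2\beta\sum_J|g_J|^{-2}=\frac2\beta\prod_{q\mid m}\sum_{j=1}^{q-1}\Big(1+\frac1j\Big)=\frac{2m}\beta\prod_{q\mid m}h(q). \qedhere
\]
\end{proof}

We now split a relation into cosets, as in the classical theory of vanishing sums \cite{Lenstra}.

\begin{lemma}\label{lem:step}
If $m$ is squarefree and $p\nmid m$, then for every $\alpha>0$,
\[
\Theta(\Lambda_{mp},\alpha)\leq\Theta(\Lambda_m,\alpha)^p\,\Theta(L_m,\alpha p).
\]
\end{lemma}

\begin{proof}
The group $\mu_{mp}$ is the union of the cosets $\zeta_p^j\mu_m$. Accordingly, write a vector in $\Z^{\mu_{mp}}$ as $(r_0,\ldots,r_{p-1})$ with $r_j\in\Z^{\mu_m}$. It is a relation when $\sum_j\sigma(r_j)\zeta_p^j=0$. The minimal polynomial of $\zeta_p$ over $\Q(\zeta_m)$ is $1+x+\cdots+x^{p-1}$, so this happens exactly when all the $\sigma(r_j)$ are equal. By (\ref{eq:kernel}),
\[
\Theta(\Lambda_{mp},\alpha)=\sum_{w\in L_m}\Bigg(\sum_{\substack{r\in\Z^{\mu_m}\\ \pi_m(r)=w}}e^{-\alpha|r|^2}\Bigg)^p .
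\]
In the inner sum $|r|^2=|w|^2+|r-w|^2$, and $r-w$ runs over a translate of $\Lambda_m$ inside the real span of $\Lambda_m$. By Lemma \ref{lem:gauss}, the inner sum is at most $e^{-\alpha|w|^2}\Theta(\Lambda_m,\alpha)$. This gives the stated bound.
\end{proof}

\begin{lemma}\label{lem:count}
There is a function $\delta(P)$, tending to $0$ as $P\to\infty$, such that
\[
\log\Theta(\Lambda_m,\alpha)\leq\frac{\delta(P)}{\alpha}\,m
\]
for every $\alpha>0$ and every squarefree $m$ whose prime factors all exceed $P$.
\end{lemma}

\begin{proof}
Lemmas \ref{lem:quotient} and \ref{lem:step} give, for squarefree $m$ and $p\nmid m$,
\[
\frac{\log\Theta(\Lambda_{mp},\alpha)}{mp}\leq\frac{\log\Theta(\Lambda_m,\alpha)}{m}+\frac{2}{\alpha p^2}\prod_{q\mid m}h(q).
\]
Start from $\Lambda_1=\{0\}$ and adjoin the prime factors in increasing order. Since $h(q)\geq1$, we obtain the required inequality with
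\[
\delta(P)=\sum_{p>P}\frac2{p^2}\prod_{q<p}h(q).
\]
It remains to prove the following.

\begin{claim}
The series $\sum_pp^{-2}\prod_{q<p}h(q)$ converges.
\end{claim}

The sequence $H_{k-1}-\log k$ increases to Euler's constant, which is less than $3/5$. Hence
\[
\log h(q)\leq\frac{H_{q-1}-1}{q}\leq\frac{\log q}{q}-\frac{2}{5q}.
\]
Mertens' estimates \cite[Chapter 22]{HardyWright} state that
\[
\sum_{q<x}\frac{\log q}q=\log x+O(1),\qquad\sum_{q<x}\frac1q=\log\log x+O(1).
\]
So $\prod_{q<p}h(q)=O\big(p(\log p)^{-2/5}\big)$, and the term of the series indexed by $p$ is $O\big(1/(p(\log p)^{2/5})\big)$. By the second estimate, the primes with $2^k\leq\log p<2^{k+1}$ contribute $O(2^{-2k/5})$ in total. Summing over $k$ proves the claim and the lemma.
\end{proof}

\begin{corollary}\label{cor:few}
For every positive integer $D$ there is a $P$ such that, if $m$ is squarefree and its prime factors all exceed $P$, then $\mu_m$ has at most $2^m$ relations $r$ with $\|r\|_\infty\leq D$.
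\end{corollary}

\begin{proof}
Take $\alpha=1/(3D^2)$, and choose $P$ with $\delta(P)\leq\alpha/3$. Each such relation has $\alpha|r|^2\leq m/3$. So their number is at most $e^{m/3}\Theta(\Lambda_m,\alpha)\leq e^{2m/3}<2^m$.
\end{proof}

\subsection{Independent subsets}

The next lemma passes from few relations to none. Its proof borrows the idea of standard monomials from the theory of Gr\"obner bases, which is used in a similar way to find shattered sets in \cite{ARS}.

\begin{lemma}\label{lem:extract}
Let $K$ be a positive integer and $D=(16K)^4$. Let $S$ be a set of $m\geq1$ elements of an abelian group, with at most $2^m$ relations $r$ satisfying $\|r\|_\infty\leq D$. Then $S$ has a $K$-independent subset with more than $3m/4$ elements.
\end{lemma}

\begin{proof}
Order the nonnegative vectors $x\in\Z^S$ first by $\|x\|_1$ and then lexicographically. This is a well-ordering, and it is preserved by addition. Call $x$ \emph{reduced} if it is the least nonnegative vector with its value of $\sigma$.

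If $x$ is reduced and $0\leq z\leq x$ coordinatewise, then $z$ is reduced. Indeed, if $z'$ preceded $z$ and had the same sum, then $x-z+z'$ would precede $x$ and have the same sum.

By hypothesis, $\sigma$ takes any given value at most $2^m$ times on $\{0,\ldots,D\}^S$. So it takes more than $(D/2)^m$ distinct values there. Each of them is the sum of a reduced vector $x$ with $\|x\|_1\leq Dm$.

Let us count the nonnegative vectors with $\|x\|_1\leq Dm$ that have at most $3m/4$ coordinates of size at least $K$. Put $\tau=1-1/D$, so that $\tau^{-D}\leq4$ and $\sum_{k\geq0}\tau^k=D$. Each of these vectors satisfies $1\leq4^m\tau^{\|x\|_1}$. Summing this inequality according to the set $T$ of coordinates of size at least $K$, we see that their number is at most
\[
4^m\sum_{\substack{T\subseteq S\\|T|\leq3m/4}}D^{|T|}K^{m-|T|}\leq\big(8KD^{3/4}\big)^m=(D/2)^m .
\]
Hence there is a reduced $x$ for which $B=\{y:x_y\geq K\}$ has more than $3m/4$ elements.

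Let $r$ be a relation supported on $B$ with $\|r\|_\infty\leq K$. Its positive and negative parts are both at most $x$ coordinatewise, so both are reduced. They have the same sum, and therefore they are equal. Thus $r=0$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:random}.}
Let $P\geq2$ be given by Corollary \ref{cor:few} for $D=(16K)^4$. Write $n=ab$, where the prime factors of $a$ are at most $P$ and those of $b$ exceed $P$. Let $m$ be the product of the distinct primes dividing $b$.

We first treat $\mu_b$. By Corollary \ref{cor:few} and Lemma \ref{lem:extract}, $\mu_m$ has a $K$-independent subset $B_0$ with more than $3m/4$ elements. Choose representatives $t_1,\ldots,t_{b/m}$ for the cosets of $\mu_m$ in $\mu_b$. They span $\Q(\zeta_b)$ over $\Q(\zeta_m)$, and this extension has degree $b/m$, so they are linearly independent over $\Q(\zeta_m)$. It follows that $B_1=\bigcup_jt_jB_0$ is $K$-independent, and it has more than $3b/4$ elements. Let $B_2=\rho B_1$, with $\rho$ uniformly random in $\mu_b$. Each element of $\mu_b$ is missed with probability less than $1/4$, so any two are both in $B_2$ with probability at least $1/2$.

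Next we treat $\mu_a$. For each prime power $p^e$ exactly dividing $a$, form $Y_p\subset\mu_{p^e}$ by deleting one uniformly random element from each coset of $\mu_p$. All random choices are made independently. If $p$ is odd, any two elements of $\mu_{p^e}$ are both in $Y_p$ with probability at least $1-2/p$. If $p=2$, then $\pm Y_2=\mu_{2^e}$ always. Each coset of $\mu_p$ sums to zero, so the product set $Y=\prod_{p\mid a}Y_p$ spans $\Q(\zeta_a)$ over $\Q$. Thus $Y$ spans $\Q(\zeta_n)$ over $\Q(\zeta_b)$. It has $\varphi(a)=[\Q(\zeta_n):\Q(\zeta_b)]$ elements, so it is linearly independent over $\Q(\zeta_b)$.

Consequently the product set $B=YB_2$ is $K$-independent. Decomposing $y$ and $y'$ into their components in $\mu_b$ and in the groups $\mu_{p^e}$, we find that both lie in $\pm B$ with probability at least
\[
c_K=\frac12\prod_{3\leq p\leq P}\Big(1-\frac2p\Big)>0 .
\]
This number does not depend on $n$.
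\qed

\medskip
\noindent\emph{Proof of Theorem \ref{thm:main}.}
Any finite set $S$ of roots of unity lies in $\mu_n$ for some even $n$. Let $B$ be given by Theorem \ref{thm:random} with $K=2$. Let $E$ contain one element of each pair $\{y,-y\}$ in $\mu_n$. The set $E\cap\pm B$ is obtained from $B$ by changing signs, so it is $2$-independent. It contains each element of $E$ with probability at least $c_2$. By Theorem \ref{thm:riesz}, $\mu_n$ satisfies (\ref{eq:sidon}) with $\kappa=c_2^2/18$.

For the second statement, choose an outcome with $|S\cap\pm B|\geq c_2|S|$. Discarding one element of each pair $\{y,-y\}$ contained in $S\cap\pm B$ leaves a quasi-independent subset with at least $c_2|S|/2$ elements.
\qed

\begin{remark}
The same argument gives a $K$-independent subset of size at least $c_K|S|/2$, for every $K$. The constant cannot be chosen independently of $K$. For fixed $n$ and large $K$, every $K$-independent subset of $\mu_n$ is linearly independent, and so has at most $\varphi(n)$ elements.
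\end{remark}

\section{Paths and cycles}

In this section we carry the Sidon property over to the real line. The eigenvalues of all paths and cycles belong to the set
\[
\mathcal C=\{y+\overline y: y\text{ is a root of unity}\}.
\]

\begin{theorem}\label{thm:cos}
The set $\mathcal C\subset\R$ is a Sidon set.
\end{theorem}

\begin{proof}
Let $n$ be even, and let $E$ be the set of positive numbers of the form $y+\overline y$ with $y\in\mu_n$. Every finite subset of $\mathcal C$ lies in $\pm E\cup\{0\}$ for some such $n$. For each $\theta\in E$, fix $y_\theta\in\mu_n$ with $\theta=y_\theta+\overline{y_\theta}$. Take $B$ from Theorem \ref{thm:random} with $K=4$, and define
\[
B'=\{\theta\in E: y_\theta\in\pm B\text{ and }\overline{y_\theta}\in\pm B\}.
\]
Each element of $E$ is in $B'$ with probability at least $c_4$.

We check that $B'$ is $2$-independent. Suppose that $\sum_{\theta\in B'}r_\theta(y_\theta+\overline{y_\theta})=0$ with $|r_\theta|\leq2$. The roots of unity in this sum belong to the set of elements of $\pm B$ with positive real part, and that set is $4$-independent. They are distinct, except that $y_\theta=\overline{y_\theta}=1$ when $\theta=2$. So each has a coefficient of absolute value at most $4$, and every $r_\theta$ must vanish. Theorem \ref{thm:riesz} now gives (\ref{eq:sidon}) with $\kappa=c_4^2/18$.
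\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:walk}.}
We have $x^*U(t)x'=\sum_r(x^*E_rx')e^{it\theta_r}$, where the $\theta_r$ are distinct elements of $\mathcal C$. The upper bound is the triangle inequality, and the lower bound is Theorem \ref{thm:cos}. Since $U(-t)=\overline{U(t)}$, the last assertion will follow once we show that $\sum_r|E_r(u,v)|\geq1/2$.

For the path with vertices $1,\ldots,n$, put $N=n+1$. Then $E_j(u,v)=\frac2N\sin\frac{\pi ju}N\sin\frac{\pi jv}N$ for $1\leq j\leq n$. Using $|\sin s|\geq\sin^2s$, we get
\[
\sum_j|E_j(u,v)|\geq\frac1{2N}\sum_{j=0}^{N-1}\Big(1-\cos\frac{2\pi ju}N\Big)\Big(1-\cos\frac{2\pi jv}N\Big)\geq\frac12 .
\]
Here each single cosine sums to zero, and the product of the two has a nonnegative sum.

For the cycle on $\Z_n$, the eigenvalues $2\cos(2\pi j/n)$ coincide only for the indices $j$ and $-j$. Hence
\[
\sum_r|E_r(u,v)|=\frac1n\sum_{j=0}^{n-1}\Big|\cos\frac{2\pi j(u-v)}n\Big|\geq\frac1n\sum_{j=0}^{n-1}\cos^2\frac{2\pi j(u-v)}n\geq\frac12 .
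\]
This completes the proof.
\qed

\section{Unit distances}

Two points of $\C$ are at unit distance with rational angle exactly when their difference is a root of unity. As in \cite{SSZ}, we bound the number of such pairs by counting walks. The gain comes from first restricting the steps to an independent set.

\begin{lemma}\label{lem:walks}
Let $B\subset\C$ be $2$-independent, and let $X$ be a set of $N$ points. At most $4N(\log_2N+1)$ unordered pairs of points of $X$ have their difference in $\pm B$.
\end{lemma}

\begin{proof}
Consider the graph on $X$ formed by these pairs, and let $M$ be its number of edges. Repeatedly deleting vertices of degree less than $M/N$ leaves a nonempty subgraph with minimum degree $d\geq M/N$. Put $k=\lfloor d/4\rfloor$. If $k=0$ then $M<4N$, so assume that $k\geq1$.

From a fixed vertex of this subgraph, count the walks of length $k$ whose steps are distinct elements of $B$ up to sign. At each step fewer than $2k$ neighbors are forbidden, so there are at least $(2k)^k$ such walks. By $2$-independence, the endpoint of a walk determines its set of signed steps. So at most $k!$ of the walks end at any one point. Therefore $(2k)^k\leq Nk!\leq Nk^k$, and $k\leq\log_2N$. We conclude that $M/N\leq d<4(\log_2N+1)$.
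\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:unit}.}
Let $X$ be a set of $N$ points in which $M$ pairs differ by a root of unity. Choose $n$ so that all these differences lie in $\mu_n$. By Theorem \ref{thm:random} with $K=2$, there is a $2$-independent set $B$ such that at least $c_2M$ of the pairs have their difference in $\pm B$. Lemma \ref{lem:walks} gives
\[
M\leq\frac4{c_2}N(\log_2N+1).
\]

For the lower bound, let $k=\lfloor\log_2N\rfloor$ and choose a prime $p>k$. The roots $\zeta_p,\ldots,\zeta_p^k$ are linearly independent over $\Q$, so they have $2^k\leq N$ distinct subset sums. Among these points, at least $k2^{k-1}\geq kN/4$ pairs differ by a root of unity.
\qed

\end{document}
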